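\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{clm}[lemma]{Claim}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\av}[1]{\left\langle #1\right\rangle_k}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Critical elements for the Zakharov system]{A critical element approach to the non-radial Zakharov system below the ground state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every solution of the energy-critical Zakharov system in $\R^4$ which starts below the ground state scatters, with no symmetry assumption. Guo and Nakanishi proved this for radial data. For general data, Candy, Herr and Nakanishi obtained global existence, and Candy reduced scattering to the non-existence of a ``critical element''. We rule out that element: it cannot be supersonic because it emits no waves, and a virial inequality excludes every other speed. In $\R^3$ we construct a critical element from a profile decomposition. We deduce that all solutions on the unstable side of the ground state, including those of negative energy, blow up in finite or infinite time. This removes the radial hypothesis from three-dimensional results of Merle and of Guo, Nakanishi and Wang.
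\end{abstract}
\maketitle

\section*{Introduction}
We study the Zakharov system \cite{Z} for Langmuir waves in a plasma,
\begin{equation}\label{Z}
(Z)\quad\left\{\begin{array}{rcl}
i\partial_tu+\Delta u&=&nu,\\
\partial_tn+\dv v&=&0,\\
\partial_tv+\nabla(n+|u|^2)&=&0,
\end{array}\right.
\end{equation}
for $(t,x)\in\R\times\R^d$ and $d\in\{3,4\}$. Here $u$ is complex, $n$ is real and $v$ is a real gradient field. Eliminating $v$ gives $\partial_t^2n-\Delta n=\Delta|u|^2$; the speed of sound has been scaled to $1$. The mass and the energy
$$
M=\int|u|^2\,dx,\qquad E=\int\Big(|\nabla u|^2+\frac{n^2+|v|^2}2+n|u|^2\Big)dx
$$
are conserved.

The energy-critical dimension is $d=4$. There the Aubin-Talenti function $W=(1+|x|^2/8)^{-1}$ gives a static solution $(W,-W^2,0)$, the ground state. The ground state conjecture asserts that all solutions with
\begin{equation}\label{below}
E<\tfrac12\|W^2\|_{L^2}^2,\qquad \|n(0)\|_{L^2}^2+\|v(0)\|_{L^2}^2\leq\|W^2\|_{L^2}^2
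\end{equation}
are global and scatter. Small data were treated in \cite{BGHN}, and Guo and Nakanishi \cite{GN} proved the conjecture for radial data. Without symmetry, Candy, Herr and Nakanishi \cite{CHN2} proved global existence. Candy \cite{Ca} then showed that a failure of scattering would produce a non-scattering solution whose orbit is precompact up to translations. As far as we know, excluding such a solution has remained open.

On the other side of the ground state one expects collapse. For $d=3$, Merle \cite{Me} proved that radial solutions of negative energy blow up in finite or infinite time. Guo, Nakanishi and Wang \cite{GNW} extended this up to the ground state threshold, again for radial solutions.

For the energy-critical nonlinear Schr\"odinger equation, the radial theorem of Kenig and Merle \cite{KM} has been extended to general data in \cite{KV,Do} and, very recently, in \cite{SZ,CH}. That equation is Galilean invariant, which gives control on the motion of a compact solution; see for instance \cite{DHR}. The system \eqref{Z} has neither Galilean nor Lorentz invariance. A compact solution may therefore have momentum $P\neq0$ and mean velocity $c\neq0$, and its virial identity then contains the additional term $c\cdot P$.

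We take the plan for constructing a critical element in $\R^3$ from the work of Gallagher, Koch and Planchon \cite{GKP}, who applied the critical element method of \cite{KM} to Navier-Stokes solutions that are only assumed to be bounded in $L^3$. In their argument a profile decomposition of a sequence of solutions yields a minimal counterexample. That solution leaves nothing behind at its final time, and a linear argument turns this into rigidity; our speed bound in $\R^4$ loosely resembles this last step. We treat \eqref{Z} in three parts:
\begin{itemize}
\item we give a profile decomposition for bounded sequences of solutions in $\R^3$ (Theorem~\ref{evol}). It is formulated with weak limits, so no scattering theory is needed;
\item we prove the ground state conjecture in $\R^4$ (Theorem~\ref{main}), which is our main result. Candy's critical element leaves no acoustic radiation behind at infinite time. From far away it looks like a point source of positive mass, and a supersonic point source does radiate, so $|c|\leq1$. We then show that below the ground state the virial functional absorbs $c\cdot P$ for all such $c$;
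\item we remove the radial hypothesis from the three-dimensional blow-up results of \cite{Me,GNW} (Theorem~\ref{grow}). Here we construct the critical element ourselves, and exclude it by a virial identity in the plane orthogonal to $P$.
\end{itemize}
Section~\ref{prelim} recalls the Cauchy theory and states the averaged conservation laws, which are proved in the appendix. Sections~\ref{profile}, \ref{scatt} and \ref{minimal} treat the three points in turn.

Several ingredients have precedents. Virial identities for \eqref{Z} go back to \cite{Me}, and the combination we use in $\R^4$ reduces to that of \cite{GN} when $c=0$. The truncated center of mass is used as in \cite{DHR}. The absence of radiation from compact solutions is a standard principle, see for example \cite{KV}. Radiation by a supersonic source is the Cherenkov effect, studied for a particle coupled to a field in \cite{FG}; compare the non-existence of supersonic Gross-Pitaevskii travelling waves \cite{Gr}. For the Schr\"odinger equation, concentration-compactness was used to prove unboundedness in \cite{GM,HR}, and a virial identity in fewer variables appears in \cite{Ma}.

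\section{Preliminaries}\label{prelim}
We write $\|\cdot\|_q$ for the norm of $L^q(\R^d)$, and $U=(u,n,v)$. The energy space is the Hilbert space
$$
\HH:=H^1(\R^d;\mathbb C)\times L^2(\R^d;\R)\times\{\nabla\phi\ :\ \phi\in\dot H^1(\R^d;\R)\}.
$$
In much of the literature the wave unknown is $N:=n-i|\nabla|\phi$, where $v=\nabla\phi$. It solves $i\partial_tN+|\nabla|N=-|\nabla||u|^2$, and $\|N\|_2^2=\|n\|_2^2+\|v\|_2^2$. The energy used in \cite{Ca,CHN2} is $E/2$.

We use the following known facts.
\begin{itemize}
\item[(F1)] The system is locally well posed in $\HH$, and higher Sobolev regularity persists (\cite{BC,GTV} for $d=3$, \cite{CHN1} for $d=4$). By a \emph{solution} we mean one given by this theory. It is continuous with values in $\HH$, it conserves $M$ and $E$, and locally in time it is a uniform limit in $\HH$ of smooth solutions.
\item[(F2)] If $d=3$, the time of existence is bounded below in terms of the $\HH$ norm of the datum \cite{BC,GTV}. Moreover, a distributional solution which is bounded and weakly continuous in $\HH$ is determined by its datum \cite{MN}.
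\end{itemize}

We set
$$
K:=\|\nabla u\|_2^2,\qquad J:=\int\im(\bar u\nabla u)\,dx,\qquad P:=J+\int nv\,dx,
$$
and we define the stress tensor and its integral by
\begin{equation}\label{stress}
\sigma:=2\re(\nabla\bar u\otimes\nabla u)+v\otimes v+\Big(n|u|^2+\frac{n^2-|v|^2}2\Big)\mathrm{Id},\qquad S:=\int\sigma\,dx.
\end{equation}

\begin{definition}
A solution $U$ defined for all $t\in\R$ is \emph{compact} if $M>0$ and there is a path $z:\R\to\R^d$ such that $\{U(t,\cdot+z(t)):t\in\R\}$ is precompact in $\HH$. A vector $c$ is a \emph{mean velocity} of $U$ if $z(T_k)/T_k\to c$ for some sequence $T_k\to+\infty$.
\end{definition}
Given such a sequence, we write $\av f:=T_k^{-1}\int_0^{T_k}f(t)\,dt$.

\begin{prop}\label{averages}
Let $U$ be a compact solution. Then $P$ is constant, and $z$ can be made Lipschitz by a bounded modification. In particular $U$ has a mean velocity. If $z(T_k)/T_k\to c$, then as $k\to\infty$
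\begin{gather}
\av{2J}\to Mc,\label{av1}\\
\av{\tr(AS)}\to Ac\cdot P\quad\text{for every real symmetric matrix }A,\label{av2}
\end{gather}
and, if $d=4$,
\begin{equation}\label{av3}
\av{\|v\|_2^2-\|n\|_2^2-\int n|u|^2}\to0.
\end{equation}
\end{prop}
From now on the path of a compact solution is taken to be Lipschitz.

\section{Profile Decompositions}\label{profile}
\subsection{Statement of the result}
In this section $d=3$. We start from the known description of the defect of compactness of $H^1\hookrightarrow L^4$.

\begin{thm}[\cite{Ge,HK}]\label{data}
Let $\{f_k\}$ be bounded in $H^1(\R^3)$. After passing to a subsequence, there is a finite or countable (possibly empty) family of profiles $f^j\in H^1$ and cores $x_k^j\in\R^3$ such that:
\begin{itemize}
\item $|x_k^j-x_k^{j'}|\to\infty$ as $k\to\infty$ if $j\neq j'$;
\item $f_k(\cdot+x_k^j)\rightharpoonup f^j$ in $H^1$;
\item the remainders $r_k^L:=f_k-\sum_{j\leq L}f^j(\cdot-x_k^j)$ satisfy
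$$\lim_{L\to\infty}\limsup_{k\to\infty}\|r_k^L\|_4=0.$$
\end{itemize}
\end{thm}
For solutions of \eqref{Z} it takes the following form.

\begin{thm}[Evolution of the profiles]\label{evol}
Let $U_k$ be solutions on intervals $I_k\ni0$ which increase to $\R$, with $\|U_k(t)\|_\HH\leq B$ on $I_k$. After passing to a subsequence, there are cores $x_k^j$, solutions $U^j$ defined on $\R$ and a number $\delta\geq0$ such that:
\begin{itemize}
\item for all $j$ and $t$, $U_k(t,\cdot+x_k^j)\rightharpoonup U^j(t)$ in $\HH$. In particular $\|U^j(t)\|_\HH\leq B$ and $M(U^j)\leq\lim_kM(U_k)$;
\item with absolutely convergent series,
\begin{equation}\label{decouple}
\begin{aligned}
\lim_kK(U_k(0))&=\sum_jK(U^j(0))+\delta,\\
\lim_kE(U_k)&\geq\sum_jE(U^j)+\delta.
\end{aligned}
\end{equation}
\end{itemize}
\end{thm}

\subsection{Proof of Theorem \ref{evol}}
We may assume that $M(U_k)$, $E(U_k)$ and $K(U_k(0))$ converge. Apply Theorem~\ref{data} to $f_k=u_k(0)$.

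Fix $j$. By \eqref{Z}, the time derivative of $U_k(t,\cdot+x_k^j)$ is bounded in $H^{-1}$. By the Arzel\`a-Ascoli theorem, a subsequence converges weakly in $\HH$, for every $t$, to a bounded and weakly continuous function $U^j(t)$. The first component converges strongly in $L^4_{\rm loc}$ by Rellich's theorem, so we can pass to the limit in $nu$ and $|u|^2$. Thus $U^j$ solves \eqref{Z} in the sense of distributions, and by (F2) it is a solution on $\R$. A diagonal extraction treats all $j$ at once. Note that $u^j(0)=f^j$.

In the rest of the proof all functions are evaluated at $t=0$. Let $g_k$ be one of $u_k$, $\nabla u_k$, $n_k$, $v_k$, and let $g^j$ be the corresponding weak limits. We expand $\|g_k-\sum_{j\leq L}g^j(\cdot-x_k^j)\|_2^2\geq0$ and use the divergence of the cores to get
\begin{equation}\label{bessel}
\sum_j\|g^j\|_2^2\leq\liminf_k\|g_k\|_2^2.
\end{equation}
Hence the first line of \eqref{decouple} defines a number $\delta\geq0$. Since $|\int n^j|u^j|^2|\leq CB\|u^j\|_{H^1}^2$, all the series converge absolutely.

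A product of two profiles with different cores tends to zero in $L^2$. With the smallness of $r_k^L$ in $L^4$, this gives
$$
\lim_{L\to\infty}\limsup_{k\to\infty}\Big\||u_k|^2-\sum_{j\leq L}|u^j(\cdot-x_k^j)|^2\Big\|_2=0.
$$
Pairing with $n_k$, we find $\int n_k|u_k|^2\to\sum_j\int n^j|u^j|^2$. This and \eqref{bessel} prove the second line of \eqref{decouple}. \qed

\section{Scattering below the ground state}\label{scatt}
\subsection{Preliminaries and statement of the main theorem}
In this section $d=4$ and $w:=\|W^2\|_2=\|\nabla W\|_2$. The sharp Sobolev inequality \cite{Au,Ta} reads
\begin{equation}\label{sob}
\|f\|_4^2\leq w^{-1}\|\nabla f\|_2^2.
\end{equation}
It implies $E\geq(1-\|n\|_2/w)K+\frac12(\|n\|_2^2+\|v\|_2^2)$. By continuity in time, a solution satisfying \eqref{below} therefore obeys
\begin{equation}\label{trap}
\|n(t)\|_2^2+\|v(t)\|_2^2\leq2E<w^2
\end{equation}
throughout its life span, which is $\R$ by \cite{CHN2}.

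\begin{thm}[Scattering]\label{main}
Let $d=4$ and let $U(0)\in\HH$ satisfy \eqref{below}. Then the solution scatters: there are $(u_\pm,N_\pm)\in H^1\times L^2$ such that
$$
\lim_{t\to\pm\infty}\Big(\|u(t)-e^{it\Delta}u_\pm\|_{H^1}+\|N(t)-e^{it|\nabla|}N_\pm\|_2\Big)=0.
$$
\end{thm}

\subsection{Proof of Theorem \ref{main}}
We deduce the result from three statements. The first is the main theorem of \cite{Ca}. The other two are new and are proved in the next subsections.

\begin{thm}[Existence of a critical element, \cite{Ca}]\label{crit}
Suppose that some solution satisfying \eqref{below} does not scatter. Then there are a global non-scattering solution $U$ satisfying \eqref{below} and a path $z:\R\to\R^4$ such that $\{U(t,\cdot+z(t)):t\in\R\}$ is precompact in $\HH$.
\end{thm}

\begin{thm}[Compact solutions are not supersonic]\label{speed}
Let $U$ be a compact solution in $\R^4$, of any size. Every mean velocity $c$ of $U$ satisfies $|c|\leq1$.
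\end{thm}

\begin{thm}[Rigidity up to the speed of sound]\label{rigid}
Let $U$ be a compact solution in $\R^4$ satisfying \eqref{below}. Then $U$ has no mean velocity with $|c|\leq1$.
\end{thm}

Suppose Theorem~\ref{main} fails, and let $U$ be given by Theorem~\ref{crit}. If $M=0$, then $u\equiv0$ and $N$ is a free wave, so $U$ scatters. Hence $M>0$ and $U$ is compact. By Proposition~\ref{averages} it has a mean velocity, and Theorems~\ref{speed} and~\ref{rigid} contradict each other. \qed

\subsection{Proof of Theorem \ref{speed}}
Call $\psi$ a \emph{test wave} if it is a real solution of $\partial_t^2\psi=\Delta\psi$ whose Cauchy data have Fourier transforms in $C_c^\infty(\R^4\setminus\{0\})$. This class is invariant under translations and dilations of space-time. The norm $\|\nabla_{t,x}\psi(t)\|_2$ is constant, and stationary phase gives
\begin{equation}\label{decay}
\|\nabla_{t,x}\psi(t)\|_\infty+\|\Delta\psi(t)\|_\infty\leq C_\psi(1+|t|)^{-3/2}.
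\end{equation}
The right-hand side is integrable in time, which is where we use $d=4$.

\medskip\noindent\emph{Step 1: $U$ does not radiate.} For a test wave $\psi$, set
$$
I(t):=\int(n\,\partial_t\psi-v\cdot\nabla\psi)\,dx.
$$
The last two equations of \eqref{Z} give $I'(t)=-\int|u|^2\Delta\psi\,dx$. By \eqref{decay}, the bounded family $\nabla_{t,x}\psi(t,\cdot+z(t))$ tends weakly to zero in $L^2$ as $|t|\to\infty$. The functions $(n,v)(t,\cdot+z(t))$ stay in a compact subset of $L^2$, so $I(t)\to0$. Therefore
\begin{equation}\label{norad}
\int_\R\int_{\R^4}|u|^2\Delta\psi\,dx\,dt=0\quad\text{for every test wave }\psi.
\end{equation}

\medskip\noindent\emph{Step 2: reduction to a point source.} Let $z(T_k)/T_k\to c$ and set $\gamma_k(t):=z(T_kt)/T_k$. These paths have a common Lipschitz constant. Along a subsequence they converge locally uniformly to a Lipschitz path $\gamma$ with $\gamma(0)=0$ and $\gamma(1)=c$. We apply \eqref{norad} to $\psi(t/T_k,x/T_k)$ and change variables:
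$$
\int_\R\int_{\R^4}\big|u(T_kt,z(T_kt)+y)\big|^2\,\Delta\psi\Big(t,\gamma_k(t)+\frac y{T_k}\Big)\,dy\,dt=0.
$$
The measures $|u(s,z(s)+y)|^2dy$, $s\in\R$, have mass $M$ and form a tight family. For each $t$, the inner integral thus tends to $M\Delta\psi(t,\gamma(t))$. It is bounded by $MC_\psi(1+|t|)^{-3/2}$. Since $M>0$, dominated convergence yields
\begin{equation}\label{point}
\int_\R\Delta\psi(t,\gamma(t))\,dt=0\quad\text{for every test wave }\psi.
\end{equation}

\medskip\noindent\emph{Step 3: reduction to a straight line.} Suppose $|c|>1$. As $c=\int_0^1\gamma'(t)\,dt$, there is a time $t_0$ at which $\theta:=\gamma'(t_0)$ exists and $|\theta|>1$. Applying \eqref{point} to $\psi\big((t-t_0)/\lambda,(x-\gamma(t_0))/\lambda\big)$, with $\lambda>0$, gives
$$
\int_\R\Delta\psi\Big(t,\frac{\gamma(t_0+\lambda t)-\gamma(t_0)}\lambda\Big)dt=0.
$$
We let $\lambda\to0$, using \eqref{decay} again, and obtain
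\begin{equation}\label{line}
\int_\R\Delta\psi(t,t\theta)\,dt=0\quad\text{for every test wave }\psi.
\end{equation}

\medskip\noindent\emph{Step 4: a supersonic line radiates.} Take $h\in C_c^\infty((0,\infty))$, non-negative and not identically zero, and consider the test wave
$$
\psi(t,x):=\int_{\R^4}\cos(t|\xi|)\cos(x\cdot\xi)\,\frac{h(|\xi|)}{|\xi|^2}\,d\xi.
$$
Put $q(\xi):=|\xi|-\theta\cdot\xi$. By the symmetry $\xi\mapsto-\xi$,
$$
-\Delta\psi(t,t\theta)=\int_{\R^4}\cos(tq(\xi))\,h(|\xi|)\,d\xi=\int_\R\cos(ts)\,g(s)\,ds,
$$
where $g(s):=\int_{\{q=s\}}h(|\xi|)\,|\nabla q|^{-1}$ is a surface integral. Because $|\nabla q|\geq|\theta|-1>0$, we have $g\in C_c^\infty(\R)$. Because $|\theta|>1$, the cone $\{q=0\}$ meets every sphere centered at the origin, so $g(0)>0$. Fourier inversion gives
$$
-\int_\R\Delta\psi(t,t\theta)\,dt=2\pi g(0)>0,
$$
contradicting \eqref{line}. \qed

\subsection{Proof of Theorem \ref{rigid}}
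Suppose $z(T_k)/T_k\to c$ with $|c|\leq1$. In dimension four, \eqref{stress} gives
$$
\tr S=2K+4\int n|u|^2+2\|n\|_2^2-\|v\|_2^2.
$$
We take $A=\mathrm{Id}$ in \eqref{av2} and add $\frac32$ times \eqref{av3}. This shows that $\av G\to0$, where
$$
G:=2K+\frac52\int n|u|^2+\frac12\|n\|_2^2+\frac12\|v\|_2^2-c\cdot J-c\cdot\int nv.
$$
On the set $\{u\neq0\}\subset\HH$ define
$$
\widetilde K:=K-\frac{|J|^2}M,\qquad
\V:=2\widetilde K+\frac52\int n|u|^2+\frac12\big(\|n\|_2-\|v\|_2\big)^2.
$$
Since $|c|\leq1$, we have $c\cdot\int nv\leq\|n\|_2\|v\|_2$, and so
$$
\V\leq G+c\cdot J-\frac{2|J|^2}M.
$$
By \eqref{av1}, $\av{c\cdot J}\to M|c|^2/2$. By \eqref{av1} and the Cauchy-Schwarz inequality,
$$
\av{\frac{2|J|^2}M}\geq\frac2M\,|\av J|^2\to\frac{M|c|^2}2.
$$
We conclude that
\begin{equation}\label{nonpos}
\limsup_{k\to\infty}\av\V\leq0.
\end{equation}
We need the following inequality, whose proof is given just below.

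\begin{clm}\label{pos}
If $(u,n,v)\in\HH$ satisfies $u\neq0$, $2E<w^2$ and $\|n\|_2^2+\|v\|_2^2<w^2$, then $\V>0$.
\end{clm}

The closure of $\{U(t,\cdot+z(t))\}$ is compact. Its elements have the same mass and energy as $U$ and satisfy \eqref{trap}, so the claim applies to all of them. The functional $\V$ is continuous on this set and invariant under translations. Hence $\inf_t\V(U(t))>0$, which contradicts \eqref{nonpos}. \qed

\medskip\noindent{\bf Proof of Claim \ref{pos}.} With $\xi:=J/M$ we have $\widetilde K=\|\nabla(e^{-ix\cdot\xi}u)\|_2^2>0$. Set
$$
a:=\|n\|_2/w,\qquad b:=\|v\|_2/w,\qquad\mu:=\widetilde K/w^2,
$$
so that $a^2+b^2<1$ and $\mu>0$. Applying \eqref{sob} to $e^{-ix\cdot\xi}u$ gives $\int n|u|^2\geq-w^2a\mu$. Consequently
\begin{equation}\label{lower}
2w^{-2}\V\geq(a-b)^2-(5a-4)\mu.
\end{equation}
The right-hand side is positive if $a<4/5$. It is also positive if $a=4/5$, since then $b<3/5$.

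Now let $4/5<a<1$. From $\widetilde K\leq K$ and $2E<w^2$ we get
$$
2(1-a)\mu<1-a^2-b^2.
$$
We multiply \eqref{lower} by $2(1-a)$ and insert this bound:
\begin{align*}
4(1-a)w^{-2}\V&>2(1-a)(a-b)^2-(5a-4)(1-a^2-b^2)\\
&=(3a-2)\,b^2-4a\,b(1-a)+(3a+4)(1-a)^2.
\end{align*}
The last line is a quadratic form evaluated at $(b,1-a)$. Its diagonal coefficients are positive, and its determinant is
$$
(3a-2)(3a+4)-4a^2=(5a-4)(a+2)>0.
$$
Hence $\V>0$. \qed

\begin{remark}
For $|c|>1$ the wave part $\frac12\|n\|_2^2+\frac12\|v\|_2^2-c\cdot\int nv$ of $G$ is indefinite. The virial argument thus stops at the speed of sound, where Theorem~\ref{speed} takes over.
\end{remark}

\section{Minimal bounded solutions and blow-up}\label{minimal}
We return to $d=3$. Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$ and put $M_Q:=\|Q\|_2^2$. Then $\|\nabla Q\|_2^2=3M_Q$ and $\|Q\|_4^4=4M_Q$, so the standing wave $(e^{it}Q,-Q^2,0)$ has energy $M_Q$.

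\begin{thm}[Blow-up in finite or infinite time]\label{grow}
Let $d=3$ and let $U(0)\in\HH$ satisfy
\begin{equation}\label{above}
EM<M_Q^2,\qquad\|\nabla u(0)\|_2^2\,M>3M_Q^2.
\end{equation}
If $[0,T^*)$ is the maximal forward life span of the solution, then
$$
\sup_{0\leq t<T^*}\|U(t)\|_\HH=\infty.
$$
The same holds for negative times. Condition \eqref{above} is satisfied whenever $E\leq0$ and $u(0)\neq0$.
\end{thm}

As in the radial results \cite{Me,GNW}, we do not show that $T^*$ is finite. The proof uses a version of the usual variational estimates in which each direction is treated separately. For a unit vector $e$, let $K_e:=\|e\cdot\nabla u\|_2^2$.

\begin{lemma}\label{var}
Let $M_0>0$ and $\kappa:=M_Q^2/M_0$, and let $(u,n,v)\in\HH$ have mass $M\leq M_0$.
\begin{itemize}
\item[(i)] If $K\leq3\kappa$, then $E\geq K/3$.
\item[(ii)] If $K>3\kappa$ and $E<\kappa$, then $K_e>\kappa$ for every unit vector $e$.
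\end{itemize}
\end{lemma}
\begin{proof}
Completing the square in $n$ gives $E\geq K-\frac12\|u\|_4^4$. The sharp Gagliardo-Nirenberg inequality \cite{We}, in which $Q$ is extremal, gives
$$
\|u\|_4^4\leq4\kappa^{-1/2}(K/3)^{3/2}.
$$
This proves (i).

For (ii), complete $e$ to an orthonormal basis $e,e',e''$. A dilation of determinant one along these axes preserves $\|u\|_2$ and $\|u\|_4$. It can be chosen to replace $K$ by $3(K_eK_{e'}K_{e''})^{1/3}$. Writing $K_e=\kappa s^2$ with $s\geq0$, we obtain
$$
\tfrac12\|u\|_4^4\leq2s\,(K_{e'}K_{e''})^{1/2}\leq s\,(K-K_e).
$$
If $s\leq1$ and $K>3\kappa$, it follows that
\begin{align*}
E&\geq K_e+(1-s)(K-K_e)\geq\kappa\big(s^2+(1-s)(3-s^2)\big)\\
&=\kappa\big(1+(1-s)^2(2+s)\big)\geq\kappa.
\end{align*}
So $E<\kappa$ forces $s>1$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{grow}.} Let $M_0$ be the mass of $U$ and $\kappa:=M_Q^2/M_0$. Then \eqref{above} says that $E(U)<\kappa$ and $K(U(0))>3\kappa$. The last assertion of the theorem follows from Lemma~\ref{var}(i). The symmetry $(u,n,v)(t)\mapsto(\bar u,n,-v)(-t)$ reduces negative times to positive ones.

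Suppose that $\|U(t)\|_\HH\leq B$ on $[0,T^*)$. Then $T^*=\infty$ by (F2). Put $E_0:=\max\{E(U),0\}<\kappa$, and let $\A$ be the set of solutions $\widetilde U$ defined on $\R$ which satisfy, for all $t$,
\begin{equation}\label{class}
\|\widetilde U(t)\|_\HH\leq B,\quad M(\widetilde U)\leq M_0,\quad E(\widetilde U)\leq E_0,\quad K(\widetilde U(t))>3\kappa.
\end{equation}
Under the second and third conditions, Lemma~\ref{var}(i) shows that $K$ never equals $3\kappa$. The fourth condition therefore holds at all times if it holds at one.

\medskip\noindent\emph{Step 1: if the solutions $U_k$ in Theorem~\ref{evol} satisfy \eqref{class} on $I_k$, then one of the profiles belongs to $\A$.} If $K(U^j(0))\leq3\kappa$ for all $j$, then \eqref{decouple} and Lemma~\ref{var}(i) give
$$
E_0\geq\frac13\sum_jK(U^j(0))+\delta\geq\frac13\lim_kK(U_k(0))\geq\kappa,
$$
which is false. So at least one profile has $K(U^j(0))>3\kappa$. The profiles with $K(U^j(0))\leq3\kappa$ have non-negative energy. If all those with $K(U^j(0))>3\kappa$ had energy greater than $E_0\geq0$, we would get $\sum_jE(U^j)>E_0$, contrary to \eqref{decouple}. One of them thus has energy at most $E_0$, and it belongs to $\A$.

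\medskip\noindent\emph{Step 2: existence of a critical element.} Step 1 applied to $U_k:=U(k+\cdot)$ shows that $\A$ is not empty. Let $M_c:=\inf_\A M$. Step 1 applied to a minimizing sequence shows that $M_c$ is attained, and in particular $M_c>0$. Let $E_c$ be the infimum of the energy over the elements of $\A$ of mass $M_c$. It is finite because of the bound $B$.

Consider any sequence $U_k\in\A$ with $M(U_k)=M_c$ and $E(U_k)\to E_c$, and let $U^j\in\A$ be a profile given by Step 1. Its mass is at most $M_c$, hence equal to $M_c$. So $u_k(0,\cdot+x_k^j)\to u^j(0)$ strongly in $L^2$, and by interpolation in $L^4$. The term $\int n|u|^2$ of the energy therefore passes to the limit. The other terms are weakly lower semicontinuous, so $E(U^j)\leq E_c$. By the definition of $E_c$ there is equality, and the norms converge. Thus, along a subsequence,
\begin{equation}\label{strong}
U_k(0,\cdot+x_k^j)\to U^j(0)\quad\text{strongly in }\HH.
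\end{equation}
In particular there is $U_c=(u_c,n_c,v_c)\in\A$ with mass $M_c$ and energy $E_c$.

\medskip\noindent\emph{Step 3: $U_c$ is compact.} Choose $z(t)$ to maximize
$$y\mapsto\int_{|x-y|\leq1}|u_c(t,x)|^2\,dx.$$
Let $\{t_k\}$ be any sequence of times. By \eqref{strong} applied to $U_c(t_k+\cdot)$, there are points $y_k$ such that $U_c(t_k,\cdot+y_k)$ converges in $\HH$ along a subsequence. The limit has mass $M_c>0$, so the maxima defining $z(t_k)$ are bounded away from zero. Tightness then shows that $z(t_k)-y_k$ is bounded. Hence $U_c(t_k,\cdot+z(t_k))$ has a convergent subsequence.

\medskip\noindent\emph{Step 4: rigidity.} Choose a unit vector $e$ such that the momentum $P$ of $U_c$ lies in $\R e$, and let $A:=\mathrm{Id}-e\otimes e$. Then $Ac\cdot P=0$ for every $c$, so Proposition~\ref{averages} gives $\av{\tr(AS)}\to0$ along some sequence $T_k$. On the other hand, \eqref{stress} and Lemma~\ref{var}(ii) give, at every time,
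\begin{align*}
\tr(AS)&=2(K-K_e)+2\int n_c|u_c|^2+\|n_c\|_2^2-\|e\cdot v_c\|_2^2\\
&=2E_c-2K_e-\|v_c\|_2^2-\|e\cdot v_c\|_2^2\ \leq\ -2(\kappa-E_0)<0.
\end{align*}
This contradiction proves the theorem. \qed

\appendix
\section{Averaged conservation laws}
We prove Proposition~\ref{averages}. Write $\rho:=|u|^2$, $\mathbf j:=\im(\bar u\nabla u)$ and $\mathbf p:=\mathbf j+nv$. For a smooth solution,
\begin{align*}
\partial_t\mathbf j&=-2\dv\re(\nabla\bar u\otimes\nabla u)+\tfrac12\nabla\Delta\rho-\rho\nabla n,\\
\partial_t(nv)&=-\dv(v\otimes v)+\tfrac12\nabla(|v|^2-n^2)-n\nabla\rho.
\end{align*}
The second line uses $(v\cdot\nabla)v=\frac12\nabla|v|^2$, which holds because $v=\nabla\phi$. Normalizing $\phi\in L^{2d/(d-2)}$, we also have $\partial_t\phi=-n-\rho$. Hence
\begin{align}
\partial_t\rho+2\dv\mathbf j&=0,\label{c1}\\
\partial_t\mathbf p+\dv\sigma&=\tfrac12\nabla\Delta\rho,\label{c2}\\
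\partial_t(n\phi)+\dv(\phi v)&=|v|^2-n^2-n\rho.\label{c3}
\end{align}
All the densities and fluxes here are continuous maps from $\HH$ to $L^1_{\rm loc}$. By (F1), the identities therefore hold for every solution, when tested against functions which are smooth and compactly supported in $x$ and Lipschitz in $t$.

Fix a smooth $\chi$ with $0\leq\chi\leq1$, equal to $1$ on the unit ball and supported in the ball of radius $2$, and let $\chi_R:=\chi(\cdot/R)$ for $R\geq1$. Testing \eqref{c2} with $\chi_R$ and letting $R\to\infty$ shows that $P$ is constant.

Now let $U$ be compact. Below, constants may depend on $U$ but not on $t$ or $R$. Since $H^1\hookrightarrow L^4$,
$$
\varepsilon(R):=R^{-2}+\sup_t\int_{|x-z(t)|\geq R}\big(|\nabla u|^2+|u|^2+|u|^4+n^2+|v|^2\big)\,dx
$$
tends to zero as $R\to\infty$.

\medskip\noindent\emph{The path.} By \eqref{c1}, for fixed $s$ the function $t\mapsto\int\chi_R(x-z(s))\rho(t,x)\,dx$ has derivative $O(1/R)$. Fix $R$ so large that this derivative is at most $M/4$ in absolute value and $\varepsilon(R)\leq M/4$. For $|t-s|\leq1$, the ball $B(z(s),2R)$ then carries mass at least $M/2$ at time $t$, so it meets $B(z(t),R)$. Thus $|z(t)-z(s)|\leq3R$. The piecewise affine path which agrees with $z$ at integer times is Lipschitz and stays at bounded distance from $z$. We replace $z$ by this path. Precompactness is preserved, and we redefine $\varepsilon(R)$ accordingly.

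\medskip\noindent\emph{The averages.} Let $y:=x-z(t)$ and $b:=\chi_R(y)Ay$. Then $|b|\leq CR$, $|\nabla b|+|\partial_tb|\leq C$ and $|\Delta\dv b|\leq CR^{-2}$. On $\{|y|\leq R\}$ we have $\nabla b=A$ and $\partial_tb=-Az'$. So \eqref{c1} and \eqref{c2} give, for almost every $t$,
\begin{align*}
\frac d{dt}\int\chi_R(y)\,y\,\rho\,dx&=2J-Mz'+O(\varepsilon(R)),\\
\frac d{dt}\int b\cdot\mathbf p\,dx&=\tr(AS)-Az'\cdot P+O(\varepsilon(R)).
\end{align*}
If $d=4$, then $\|\phi\|_4\leq C\|v\|_2$, $\|\chi_R\|_4\leq CR$ and $\|\nabla\chi_R\|_4\leq C$. By \eqref{c3} and H\"older's inequality,
\begin{align*}
\frac d{dt}\int\chi_R(y)\,n\phi\,dx&=\int\chi_R(y)(|v|^2-n^2-n\rho)+\int\phi\,\nabla\chi_R(y)\cdot(v-nz')\\
&=\|v\|_2^2-\|n\|_2^2-\int n\rho+O\big(\varepsilon(R)^{1/2}\big).
\end{align*}
Each of the three quantities being differentiated is $O(R)$, uniformly in time. We average over $[0,T_k]$, let $k\to\infty$, and then let $R\to\infty$. Since $\av{z'}\to c$, this gives \eqref{av1}, \eqref{av2} and \eqref{av3}. \qed

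\begin{thebibliography}{99}
\bibitem{Au} T. Aubin, \emph{Probl\`emes isop\'erim\'etriques et espaces de Sobolev}, J. Differential Geom. 11 (1976).
\bibitem{BGHN} I. Bejenaru, Z. Guo, S. Herr and K. Nakanishi, \emph{Well-posedness and scattering for the Zakharov system in four dimensions}, Anal. PDE 8 (2015).
\bibitem{BC} J. Bourgain and J. Colliander, \emph{On wellposedness of the Zakharov system}, Int. Math. Res. Not. (1996).
\bibitem{Ca} T. Candy, \emph{Minimal non-scattering solutions for the Zakharov system}, Adv. Differential Equations 29 (2024).
\bibitem{CHN1} T. Candy, S. Herr and K. Nakanishi, \emph{The Zakharov system in dimension $d\geq4$}, J. Eur. Math. Soc. 25 (2023).
\bibitem{CHN2} T. Candy, S. Herr and K. Nakanishi, \emph{Global wellposedness for the energy-critical Zakharov system below the ground state}, Adv. Math. 384 (2021).
\bibitem{CH} P.-H. Chung and D. Han, \emph{Threshold scattering for the three-dimensional focusing energy-critical nonlinear Schr\"odinger equation}, arXiv:2610.10658.
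\bibitem{Do} B. Dodson, \emph{Global well-posedness and scattering for the focusing, cubic Schr\"odinger equation in dimension $d=4$}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).
\bibitem{DHR} T. Duyckaerts, J. Holmer and S. Roudenko, \emph{Scattering for the non-radial 3D cubic nonlinear Schr\"odinger equation}, Math. Res. Lett. 15 (2008).
\bibitem{FG} J. Fr\"ohlich and Z. Gang, \emph{Emission of Cherenkov radiation as a mechanism for Hamiltonian friction}, Adv. Math. 264 (2014).
\bibitem{GKP} I. Gallagher, G. S. Koch and F. Planchon, \emph{A profile decomposition approach to the $L^\infty_t(L^3_x)$ Navier-Stokes regularity criterion}, Math. Ann. 355 (2013).
\bibitem{Ge} P. G\'erard, \emph{Description du d\'efaut de compacit\'e de l'injection de Sobolev}, ESAIM Control Optim. Calc. Var. 3 (1998).
\bibitem{GTV} J. Ginibre, Y. Tsutsumi and G. Velo, \emph{On the Cauchy problem for the Zakharov system}, J. Funct. Anal. 151 (1997).
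\bibitem{GM} L. Glangetas and F. Merle, \emph{A geometrical approach of existence of blow up solutions in $H^1$ for nonlinear Schr\"odinger equation}, preprint, Universit\'e Pierre et Marie Curie (1995).
\bibitem{Gr} P. Gravejat, \emph{A non-existence result for supersonic travelling waves in the Gross-Pitaevskii equation}, Comm. Math. Phys. 243 (2003).
\bibitem{GN} Z. Guo and K. Nakanishi, \emph{The Zakharov system in 4D radial energy space below the ground state}, Amer. J. Math. 143 (2021).
\bibitem{GNW} Z. Guo, K. Nakanishi and S. Wang, \emph{Global dynamics below the ground state energy for the Zakharov system in the 3D radial case}, Adv. Math. 238 (2013).
\bibitem{HK} T. Hmidi and S. Keraani, \emph{Blowup theory for the critical nonlinear Schr\"odinger equations revisited}, Int. Math. Res. Not. (2005).
\bibitem{HR} J. Holmer and S. Roudenko, \emph{Divergence of infinite-variance nonradial solutions to the 3D NLS equation}, Comm. Partial Differential Equations 35 (2010).
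\bibitem{KM} C. E. Kenig and F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case}, Invent. Math. 166 (2006).
\bibitem{KV} R. Killip and M. Visan, \emph{The focusing energy-critical nonlinear Schr\"odinger equation in dimensions five and higher}, Amer. J. Math. 132 (2010).
\bibitem{Ma} Y. Martel, \emph{Blow-up for the nonlinear Schr\"odinger equation in nonisotropic spaces}, Nonlinear Anal. 28 (1997).
\bibitem{MN} N. Masmoudi and K. Nakanishi, \emph{Uniqueness of solutions for Zakharov systems}, Funkcial. Ekvac. 52 (2009).
\bibitem{Me} F. Merle, \emph{Blow-up results of virial type for Zakharov equations}, Comm. Math. Phys. 175 (1996).
\bibitem{SZ} Q. Su and Z. Zhao, \emph{Scattering below the ground state for the three-dimensional focusing energy-critical NLS}, arXiv:2609.30228.
\bibitem{Ta} G. Talenti, \emph{Best constant in Sobolev inequality}, Ann. Mat. Pura Appl. 110 (1976).
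\bibitem{We} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983).
\bibitem{Z} V. E. Zakharov, \emph{Collapse of Langmuir waves}, Sov. Phys. JETP 35 (1972).
\end{thebibliography}
\end{document}
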